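\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Doubling measures and elliptic measures]{Every doubling measure on the sphere\\ is an elliptic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which measures are elliptic measures. For non-divergence operators on a ball, they are exactly the doubling measures. For divergence form operators on a bounded uniform domain in $\R^n$ with the capacity density condition, they are exactly the doubling measures that decay uniformly with an exponent greater than $n-2$, and a scalar coefficient always suffices. We also characterize the compact sets charged by some doubling measure on $\R^d$, and those charged by all.
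\end{abstract}

\maketitle

\section{Introduction}

Let $E\subseteq\R^n$ be closed. We call a Borel measure $\mu$ carried by $E$ \emph{doubling on $E$} when, for some constant $C$,
\begin{equation}\label{E:doubling}
0<\mu(B(y,2r))\le C\mu(B(y,r))<\infty\qquad(y\in E,\ r>0).
\end{equation}
Garnett, Killip and Schul \cite{GKS} found a doubling measure on $\R^d$, $d\geq2$, that gives positive mass to a rectifiable curve. The doubling measures that do this have since been characterized \cite{AM,BS1}, and there are higher-dimensional examples \cite{BS2,Badger}. We take up two questions about the whole class. Elliptic measures are a principal source of doubling measures in analysis: which doubling measures arise in this way? And which sets can a doubling measure charge?

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain. Let $A$ be a measurable field of symmetric matrices on $\Omega$ that is \emph{uniformly elliptic}, meaning $\Lambda^{-1}I\le A\le\Lambda I$ for some $\Lambda$. Given $\psi\in C^\infty(\R^n)$, let $u$ solve $\Div(A\nabla u)=0$ with $u-\psi\in H^1_0(\Omega)$. The \emph{elliptic measure} with pole $X_0\in\Omega$ is the probability measure $\omega$ on $\partial\Omega$ such that
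$$
u(X_0)=\int\psi\,d\omega\qquad\text{for all }\psi.
$$
If $\Omega$ is the open unit ball $\B$ and $A$ is continuous in $\B$, the same formula defines the elliptic measure of the \emph{non-divergence operator} $A:D^2=\sum a_{ij}\partial_i\partial_j$. Now $u\in C(\overline\B)$ is the unique solution that equals $\psi$ on $\partial\B$ and lies in $W^{2,p}_{\rm loc}$ for all $p<\infty$; see \cite[Ch.~9]{GT}. Linear functions are solutions in this case, so the pole is the barycenter of $\omega$.

\begin{theorem}\label{T:nondiv}
Let $n\ge2$. A probability measure on $\partial\B$ is an elliptic measure of some uniformly elliptic non-divergence operator if and only if it is doubling on $\partial\B$.
\end{theorem}

In divergence form there is one more condition, and we can treat rough domains. Recall that $\Omega$ is \emph{uniform} if any $X,Y\in\Omega$ are joined by a curve in $\Omega$ of length at most $C|X-Y|$, each point $Z$ of which is within arclength $C\dist(Z,\partial\Omega)$ of an endpoint. The \emph{capacity density condition} asks that the capacity of $\overline{B(y,r)}\setminus\Omega$ relative to $B(y,2r)$ be at least $cr^{n-2}$ for $y\in\partial\Omega$ and $r<\diam\Omega$.

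\begin{theorem}\label{T:div}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded uniform domain with the capacity density condition, and let $X_0\in\Omega$. For a probability measure $\mu$ on $\partial\Omega$, the following are equivalent.
\begin{enumerate}
\item[(a)] $\mu$ is the elliptic measure, with pole $X_0$, of a uniformly elliptic operator $\Div A\nabla$.
\item[(b)] The same holds with $A=aI$ for a scalar function $a$.
\item[(c)] $\mu$ is doubling on $\partial\Omega$, and there are $s>n-2$ and $C$ such that
\begin{equation}\label{E:decay}
\mu(B(y,r))\le C(r/R)^s\mu(B(y,R))\qquad(y\in\partial\Omega,\ 0<r<R\le\diam\Omega).
\end{equation}
\end{enumerate}
\end{theorem}

The necessity of these conditions is known; our contribution is the converse. In non-divergence form, doubling is proved in \cite{Bauman,FGMS}. The constant in \cite{FGMS} depends only on $n$, $\Lambda$ and the pole, so it survives approximation of $A$ by smooth coefficients. In the setting of Theorem~\ref{T:div}, let $G$ be the Green function with pole $X_0$, extended by zero. It is known that $\omega$ is doubling and that for some $\alpha>0$, all $y\in\partial\Omega$ and all small $r<R$,
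$$
\omega(B(y,r))\approx r^{n-2}\sup_{B(y,r)}G,
\qquad
\sup_{B(y,r)}G\le C(r/R)^\alpha\sup_{B(y,R)}G .
$$
See \cite{CFMS} for Lipschitz domains and \cite{AHMT,KM} for uniform ones. Thus (a) implies (c).

A converse was available in the disc. There the Beurling--Ahlfors extension \cite{BA} realizes any doubling measure with a matrix coefficient, as in Caffarelli--Fabes--Kenig \cite{CFK}. That argument uses planar quasiconformal maps. The other results closest to ours concern particular measures. David and Mayboroda \cite{DM} found a scalar coefficient on the complement of the four-corner Cantor set whose elliptic measure is proportional to length. Perstneva \cite{Perstneva} did the same for Hausdorff measure on certain planar snowflakes. By Theorem~\ref{T:div}, this happens in every dimension whenever $\partial\Omega$ is Ahlfors regular of dimension greater than $n-2$. In non-divergence form, Wu \cite{Wu2} constructed elliptic measures of arbitrarily small dimension.

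The example of \cite{GKS} separates the two theorems. Place it on each face of a cube in $\R^n$, $n\geq3$, and project radially to the sphere. By Theorem~\ref{T:nondiv}, we get a non-divergence elliptic measure that charges a rectifiable curve. In divergence form, \eqref{E:decay} forbids this.

An elliptic measure is the exit law of a diffusion. The same point of view answers the second question. For $0<\delta<1$ and bounded continuous $u$ on $\R^d$, set
$$
P_k^+u(x)=(1-\delta)\max_{|h|\le1}u(x+2^{-k}h)+\delta\int u(x+2^{-k}h)\,p(h)\,dh,
$$
where $p$ is the probability density proportional to $e^{-|h|}$. Define $P_k^-$ with $\min$ in place of $\max$. For nonempty compact $K\subset\R^d$, put $\varphi_j=\max\{0,1-2^{j/2}\dist(\cdot,K)\}$ and
$$
c^\pm_\delta(K)=\lim_{j\to\infty}P_0^\pm P_1^\pm\cdots P_j^\pm\varphi_j(0).
$$

\begin{theorem}\label{T:null}
Let $d\ge1$. These limits exist, and
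\begin{enumerate}
\item[(i)] some doubling measure on $\R^d$ charges $K$ if and only if $c_\delta^+(K)>0$ for some $\delta$;
\item[(ii)] every doubling measure on $\R^d$ charges $K$ if and only if $c_\delta^-(K)>0$ for every $\delta$.
\end{enumerate}
\end{theorem}

By inner regularity, (i) also identifies the Borel sets that are null for all doubling measures. When $d=1$, the theorem describes the compact quasisymmetrically null and thick sets. Earlier work gives sufficient conditions in terms of porosity or gap sizes, and exact answers for classes of Cantor sets \cite{Wu1,SW,ORS,CS}. Our criterion is of capacity type. It is less explicit than those conditions, but it applies to every compact set.

We prove the first two theorems by constructing a Green function together with its operator.

\subsection*{Acknowledgements:}
Several ideas below are borrowed. Prescribing the Green function is the approach of \cite{DM}. Formula \eqref{E:taylor} is Sobolev's averaged Taylor formula. The tree in \S\ref{S:tree} and Lemma~\ref{L:boundary} are modelled on Christ's cubes \cite{Christ}. That high-contrast media behave like resistor networks is a familiar principle; see \cite{BP}. The weights in Proposition~\ref{P:energy} follow Agmon's method. The operators $P_k^\pm$ are one-player relatives of tug-of-war with noise \cite{PS}.

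\section{Proofs}

Theorem~\ref{T:nondiv} is proved in \S\ref{S:nondiv}, Theorem~\ref{T:div} in \S\S\ref{S:tree}--\ref{S:cond}, and Theorem~\ref{T:null} in \S\ref{S:null}. The three arguments are independent, and each has its own notation.

\subsection{The Non-divergence Operator}\label{S:nondiv}

Let $\mu$ be a doubling probability measure on $\partial\B$, and let $X_0\in\B$ be its barycenter. Fix a smooth radial probability density $\phi_1$ that is supported in $\B$ and positive where $|Z|\le\frac12$. Put $\phi(Z)=\eps^{-n}\phi_1((Z-X_0)/\eps)$, where $\eps<\frac12(1-|X_0|)$.

For $u\in C^2(\R^n)$ we have
$$
u(y)=u(Z)+\nabla u(Z)\cdot(y-Z)+\int_0^1\tau\,(Z-y)^{\otimes2}:D^2u(y+\tau(Z-y))\,d\tau .
$$
Integrate against $\phi(Z)\,dZ\,d\mu(y)$, and substitute $X=y+\tau(Z-y)$ and $\lambda=1/\tau$. This gives
\begin{equation}\label{E:taylor}
\int u\,d\mu=\int uq\,dX+\int_\B M_1:D^2u\,dX,
\end{equation}
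where $q=\phi+\Div((X-X_0)\phi)$ and
$$
M_1(X)=\int(X-y)^{\otimes2}\kappa(X,y)\,d\mu(y),\qquad
\kappa(X,y)=\int_1^\infty\lambda^{n-1}\phi(y+\lambda(X-y))\,d\lambda .
$$
The field $M_1$ is continuous and integrable on $\B$.

The function $q$ is radial about $X_0$ and has integral one. So $\Delta k=q-\delta_{X_0}$ has a solution that vanishes outside $B(X_0,\eps)$. It is smooth away from $X_0$ and tends to $+\infty$ at $X_0$. By scaling, $k\ge-C\eps^{2-n}$. With $M=M_1+kI$, we obtain
\begin{equation}\label{E:green}
\int u\,d\mu-u(X_0)=\int_\B M:D^2u\,dX .
\end{equation}
By approximation, this also holds for $u\in W^{2,p}$ with compact support in $\B$, if $p>n$.

\begin{lemma}[The ellipticity of $M$]
If $\eps$ is small, then $M$ is positive definite, and $A=M/\tr M$ extends to a continuous uniformly elliptic field on $\B$.
\end{lemma}

\begin{proof}
For $X\in\B$, write $X=X_0+|X-X_0|e$ with $|e|=1$. Let $x^*$ be the point where the ray from $X$ in direction $e$ meets the sphere. Then $\kappa(X,\cdot)>0$ on a cap around $x^*$. No cap lies in a hyperplane and $\mu$ has full support, so $M_1(X)$ is positive definite.

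Suppose $|X-X_0|\le\eps$ and the direction of $y-X$ is within $\frac1{10}$ of $e$. After passing $X$, the ray from $y$ through $X$ spends length at least $\eps/4$ in $B(X_0,\eps/2)$. Hence $\kappa(X,y)\ge c\eps^{1-n}$. Full support and compactness now give $M_1(X)\ge c\eps^{1-n}I$, with $c$ independent of $\eps$. Fix $\eps$ so small that this dominates the negative part of $k$. Then $A$ is continuous and positive definite in $\B$, with $A(X_0)=I/n$.

It remains to consider small $t=1-|X|$. If $\kappa(X,y)>0$, then $X$ lies on a segment from $y$ to $B(X_0,\eps)$, so $|X-y|\approx t$. Only $\lambda\le2/t$ contributes to $\kappa$, so $\kappa\lesssim t^{-n}$. Therefore
$$
\tr M(X)\lesssim t^{2-n}\mu(B(x^*,t)).
$$
Next, $X_0=x^*+\lambda_0(X-x^*)$ with $\lambda_0\approx1/t$. If $c$ is small, $|y-x^*|\le2ct$ and $|\lambda-\lambda_0|\le c\lambda_0$, then $y+\lambda(X-y)\in B(X_0,\eps/2)$. So $\kappa(X,y)\gtrsim t^{-n}$ for such $y$. The cap $\{|y-x^*|\le ct\}$ is within Hausdorff distance $O(t^2)$ of a disc of radius $ct$ in the tangent plane at $x^*$, and $X$ is at distance at least $t$ from that plane. Hence for each unit vector $\xi$, this cap contains a point $y$ with $|\xi\cdot(X-y)|\gtrsim t$. The inequality persists on a cap of radius $\approx t$ around that point. By doubling,
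$$
\xi\cdot M(X)\xi\gtrsim t^{2-n}\mu(B(x^*,t)). \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:nondiv}]
Let $\omega$ be the elliptic measure of $A:D^2$ with pole $X_0$. Let $\psi$ be smooth, and convex on $\B$. Let $u$ be the corresponding solution, and put $w=u-\psi$. Take a smooth convex function $\theta$ that vanishes on a neighborhood of $(-\infty,0]$ and has $0\le\theta'\le1$. Then $\theta(w)$ has compact support in $\B$, and
$$
M:D^2\theta(w)\ge\theta'(w)\,M:D^2w\ge-M:D^2\psi .
$$
Applying \eqref{E:green} to $\theta(w)$ and to $\psi$ gives $\theta(w(X_0))\le\int\psi\,d\mu-\psi(X_0)$. Letting $\theta(t)\to\max\{t,0\}$, we find $\int\psi\,d\omega\le\int\psi\,d\mu$.

Adding a large multiple of $|X|^2-1$ makes any smooth function convex on $\B$ without changing its boundary values. So the inequality holds for every smooth $\psi$, and also for $-\psi$. Hence $\omega=\mu$.
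\end{proof}

\subsection{The Tree}\label{S:tree}

We turn to the implication (c)$\Rightarrow$(b) of Theorem~\ref{T:div}. We will embed in $\Omega$ a tree of resistors that carries unit current from $X_0$ to $\mu$. Ellipticity prevents us from insulating it perfectly, so we will then adjust the resistors to cancel the leakage exactly. Implicit constants may depend on $\Omega$, $X_0$ and $\mu$.

Normalize so that $\diam\Omega=1$ and $X_0=(\frac13,\dots,\frac13)$. A \emph{cube} will mean a closed cube in the dyadic Whitney decomposition of $\Omega$; see \cite[Ch.~VI]{Stein}. Its side $\ell(Q)$ is comparable to $\dist(Q,\partial\Omega)$, and touching cubes have sides within a factor of $4$. Let $o$ be the cube containing $X_0$. Then $\dist(X_0,\partial o)=\ell(o)/3\approx1$.

Two cubes are \emph{adjacent} if they meet in a face of one of them. A \emph{chain} is a sequence of distinct cubes, each adjacent to the next. Its \emph{length} is the sum of the sides. By following the curves in the definition of a uniform domain and erasing loops, we fix for each pair $Q,Q'$ a chain $[Q,Q']$ with two properties. Its length is $\lesssim\diam(Q\cup Q')$. Each cube $R$ in it is joined to one of the ends by a subchain of length $\lesssim\ell(R)$.

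We use two consequences. First, let $\cA(r)$ consist of all cubes in the chains $[Q,Q']$ with $\ell(Q),\ell(Q')\ge r$. These cubes have side $\gtrsim r$. By passing through the nearer ends of their chains, we see that
\begin{equation}\label{E:quasiconvex}
\text{any $R,R'\in\cA(r)$ are joined in $\cA(r)$ by a chain of length $\lesssim\diam(R\cup R')$.}
\end{equation}
Second, for $y\in\partial\Omega$, a subsequential limit of $[o,Q]$ as $Q\to y$ is an infinite chain $\gamma_y$ from $o$ that converges to $y$. The part of $\gamma_y$ beginning at any cube $R$ has length $\lesssim\ell(R)$.

In a rooted tree, we count each vertex among its own ancestors and descendants. A \emph{ray} is an infinite descending chain from the root.

\begin{lemma}\label{L:tree}
There is a tree $\cT$ of cubes, rooted at $o$, whose edges join adjacent cubes, such that:
\begin{enumerate}
\item[(T1)] every descending chain starting at $v\in\cT$ has length $\lesssim\ell(v)$;
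\item[(T2)] every point of $\partial\Omega$ is the limit of a ray;
\item[(T3)] for every $v\in\cT$ there is $y_v\in\partial\Omega$ such that all cubes of $\cT$ meeting $B(y_v,c\ell(v))$ are descendants of $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r_k=\rho^k$, where $\rho$ is small. In this proof, implicit constants do not depend on $\rho$. Choose sets $Y_0\subseteq Y_1\subseteq\cdots$ in $\partial\Omega$, with $Y_k$ maximal subject to having mutual distances greater than $r_k$. Thus $Y_0$ is a single point $y_0$.

For $y\in Y_k$, let $Q_k(y)$ be the first cube of $\gamma_y$ that lies in $B(y,r_k/3)$ together with all its successors. Then $\ell(Q_k(y))\ge c_1r_k$ for a constant $c_1\le\ell(o)$. Put $\cA_k=\cA(c_1r_k)$. Choose $c_2\le c_1$ so that two kinds of cubes have side at least $c_2r_k$: those in $\cA_k$, and those common to $\gamma_y$ and $\gamma_{y'}$ for distinct $y,y'\in Y_k$.

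We build trees $\cT_0\subseteq\cT_1\subseteq\cdots$ with the following properties. For each $y\in Y_k$, a terminal part of $\gamma_y$, called the \emph{tail} of $y$, is a descending chain in $\cT_k$ and begins at a cube of side at least $c_2r_k$. Every cube of $\cT_k$ outside the tails has side at least $c_2r_k$ and is an ancestor of a whole tail.

Start with $\cT_0=\gamma_{y_0}$. Given $\cT_{k-1}$, assign to each cube of $\cA_k\setminus\cT_{k-1}$ a parent: the next cube on a chain of least length in $\cA_k$ from it to $\cT_{k-1}$. For each $y\in Y_k\setminus Y_{k-1}$, follow parents from $Q_k(y)$ to $\cT_{k-1}$. Adding these \emph{connecting chains} to $\cT_{k-1}$ produces a tree $\cT'$. For each new $y$, all cubes of $\gamma_y\cap\cT'$ have side at least $c_2r_k$. So there is a last one, and we let the tail of $y$ begin there. The new tails lie in the disjoint balls $B(y,r_k/3)$. Add them, and delete any new cube that is not an ancestor of a cube in a tail. The result is $\cT_k$. Put $\cT=\bigcup\cT_k$.

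If $y\in Y_{k-1}$ and $\rho<c_2$, the tail of $y$ contains $Q_k(y)$. So \eqref{E:quasiconvex} shows that for $R\in\cA_k$,
\begin{equation}\label{E:near}
\text{the chain of parents from $R$ to $\cT_{k-1}$ has length $\lesssim\dist(R,Y_{k-1})+r_k$.}
\end{equation}
Thus the connecting chains at step $k$ have length $\lesssim r_{k-1}$, while the new tails have length $\lesssim r_k$. Summing over steps,
\begin{equation}\label{E:ascent}
\text{the ascent from any cube of $\cT\setminus\cT_k$ to $\cT_k$ has length $\lesssim r_k$.}
\end{equation}

For (T1), suppose $v$ was added at step $j$, and take a descending chain from $v$. If $v$ is on a tail, the part of this chain in $\cT_j$ has length $\lesssim\ell(v)$. Otherwise that part has length $\lesssim r_{j-1}\lesssim\ell(v)/\rho$. Suppose the chain leaves $\cT_j$ from a cube $u$ and enters a cube added at step $k$. Then $\ell(u)\ge c_2r_k$. By \eqref{E:ascent}, the rest of the chain has length $\lesssim r_{k-1}\lesssim\ell(u)/\rho\lesssim\ell(v)/\rho^2$.

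Property (T2) holds on the dense set $\bigcup Y_k$. It extends to all of $\partial\Omega$ by (T1) and a diagonal argument.

For (T3), let $v$ again be added at step $j$. It is an ancestor of some cube in the tail of a point $y\in Y_j$. Let $k\ge j$ be least with $r_k\le\ell(v)$. Since $\ell(v)\lesssim r_{j-1}$, we have $r_{k+1}\gtrsim\rho^2\ell(v)$. Suppose $R\in\cT$ meets $B(y,r_{k+1})$. Ascend from $R$ to $\cT_{k+1}$, using \eqref{E:ascent}. If necessary, continue up a tail added at step $k+1$, and then along a connecting chain, using \eqref{E:near}. Each stage has length $\lesssim r_{k+1}$. So $R$ has an ancestor $R^*\in\cT_k$ with
$$
\ell(R^*)\lesssim\dist(R^*,y)\lesssim r_{k+1}.
$$
For small $\rho$, this forces $R^*$ to lie on the tail of a point of $Y_k$, and by separation that point is $y$. If $v$ is an ancestor of the whole tail, we are done. Otherwise $v$ lies on the tail. All cubes before $v$ on $\gamma_y$ have side $\gtrsim\ell(v)\ge r_k$, so $R^*$ comes after $v$. Thus (T3) holds with $y_v=y$, once $\rho$ is fixed small enough.
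\end{proof}

\subsection{The Network}

Write $\hat v$ for the parent of $v$, and $\cT(v)$ for the set of its descendants. By (T1), the remaining length of a descending chain drops by a fixed factor at each step. So there is $\theta<1$ such that
\begin{equation}\label{E:geometric}
\ell(u)\lesssim\theta^j\ell(v)\quad\text{when $u$ is $j$ generations below $v$.}
\end{equation}
Order the children of each vertex, and assign to each $y\in\partial\Omega$ the lexicographically first ray converging to it. Let $S_v$ be the Borel set of points whose ray passes through $v$. The current we wish to send through $v$ is
$$
m(v)=\mu(S_v).
$$
We have $m(o)=1$, and $m(v)$ is the sum of $m$ over the children of $v$. By (T1) and (T3), $\partial\Omega\cap B(y_v,c\ell(v))\subseteq S_v\subseteq B(y_v,C\ell(v))$ and $\dist(v,y_v)\lesssim\ell(v)$. Hence $m(v)\approx\mu(B(y_v,\ell(v)))$.

Next we choose voltages. Let $g(v)$ be the supremum of $\sum_j m(v_j)\ell(v_j)^{2-n}$ over descending chains $v=v_0,v_1,\dots$. By \eqref{E:decay} and \eqref{E:geometric}, the $j$th term is at most $C\theta^{j(s+2-n)}$ times the initial one. Since $s>n-2$,
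\begin{equation}\label{E:voltage}
g(v)\approx m(v)\ell(v)^{2-n},\qquad g(\hat v)-g(v)\approx g(v).
\end{equation}
For the second relation, note that $g(\hat v)-g(v)\ge m(\hat v)\ell(\hat v)^{2-n}$. Put $E_v=g(v)m(v)$. As $m$ sums to one over each generation,
\begin{equation}\label{E:summable}
\sum_vE_v<\infty,\qquad\sum_v\ell(v)m(v)<\infty .
\end{equation}

Every cube is within a bounded number of steps of $\cT$. Indeed, the ray to a nearest boundary point contains a nearby cube of comparable side. Extend $\cT$ to a spanning tree of all the cubes by joining each remaining cube to an adjacent one that is one step closer to $\cT$. For $v\in\cT$, let $\Omega_v$ be the union of the cubes whose path to the root first meets $\cT$ at $v$. There are boundedly many of them.

Call distinct $v,v'\in\cT$ \emph{neighbors} if $\Omega_v\cap\Omega_{v'}\neq\emptyset$. Each vertex has boundedly many neighbors. By doubling, neighbors have comparable values of $\ell$, $m$ and $g$.

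\begin{lemma}[The boundary of a branch]\label{L:boundary}
For $z\in\cT$, the sum of $m(v)$ over those $v\in\cT(z)$ with a neighbor outside $\cT(z)$ is $\lesssim m(z)$.
\end{lemma}

\begin{proof}
Call $v\in\cT(z)$ \emph{exposed} if one of its descendants has a neighbor outside $\cT(z)$. Let $b_j\le m(z)$ be the sum of $m$ over the exposed vertices $j$ generations below $z$. Given $v\in\cT(z)$, let $u$ be the vertex $p$ generations below $v$ on the ray of $y_v$. All descendants of $u$, and all their neighbors, lie within $C\theta^p\ell(v)$ of $y_v$. For a large fixed $p$, (T3) shows that $u$ is not exposed. Also $m(u)\gtrsim m(v)$. Ancestors in $\cT(z)$ of exposed vertices are exposed, so $b_{j+p}\le(1-c)b_j$. Now sum over $j$.
\end{proof}

We now give the network a shape. Let $0<\eta\le\frac1{100}$. The \emph{core} of a cube $Q$ is the concentric cube $(1-\eta)Q$. Each edge of the spanning tree crosses a face $F$. Its \emph{bridge} is the box with cross-section $\frac12F$ that runs perpendicular to $F$ from one core to the other. It has length $\approx\eta\ell(F)$, and distinct bridges are disjoint.

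The \emph{node} $N_v$ is the union of the cores and bridges contained in $\Omega_v$. It is the closure of a connected Lipschitz domain and lies in the interior of $\Omega_v$. For fixed $\eta$, the pair $(N_v,\Omega_v)$ has finitely many possible shapes up to similarity. So the Poincar\'e, trace and extension inequalities hold uniformly on the nodes. For $v\ne o$, the \emph{resistor} $R_v$ is the bridge between the cubes $v$ and $\hat v$.

Choose a Lipschitz partition of unity $\{\chi_v\}$ on $\Omega$ such that:
\begin{itemize}
\item $\chi_v=1$ on $N_v$, and $|\nabla\chi_v|\lesssim_\eta1/\ell(v)$;
\item $\chi_v$ is supported in the union of the dilates $\frac{11}{10}Q$ of the cubes $Q\subseteq\Omega_v$;
\item on $R_v$, we have $\chi_v+\chi_{\hat v}=1$, and $\chi_v$ is an affine function of the axial coordinate.
\end{itemize}
The supports of $\chi_v$ and $\chi_{v'}$ meet only if $v$ and $v'$ are equal or neighbors. Our first approximation to the Green function is
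$$
G_0=\sum_vg(v)\chi_v .
$$
It satisfies $\int_{\Omega_v}|\nabla G_0|^2\lesssim_\eta E_v$, and the series converges in $H_0^1(\Omega)$ by \eqref{E:summable}. Define $a_v$ by
\begin{equation}\label{E:ohm}
a_v\int_{R_v}\nabla G_0\cdot\nabla\chi_{\hat v}=m(v).
\end{equation}
On $R_v$ we have $\nabla G_0=(g(\hat v)-g(v))\nabla\chi_{\hat v}$, so \eqref{E:voltage} gives $a_v\approx_\eta1$.

\subsection{The Conductivity}\label{S:cond}

The coefficient depends on a small number $\eps$ and on a point $\sigma=(\sigma_v)_{v\ne o}$ of the compact product space $\Sigma=\prod_{v\neq o}[\frac12,2]$. Set
$$
a=\begin{cases}1/\eps&\text{on the nodes},\\ \sigma_va_v&\text{on }R_v,\\ \eps&\text{elsewhere.}\end{cases}
$$
We always take $\eps$ so small, depending on $\eta$, that $\eps\le a\le1/\eps$.

Let $f$ be the uniform probability density on $B(X_0,\ell(o)/10)\subset N_o$. Let $H$ be the space of functions in $H^1_0(\Omega)$ that have mean zero on every node. There is a unique $h\in H$ such that $G=G_0+h$ satisfies
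\begin{equation}\label{E:weak}
\int a\nabla G\cdot\nabla\varphi=\int f\varphi
\end{equation}
for all $\varphi\in H$. Two propositions remain. The first says that $h$ is small at every location and scale. The second chooses $\sigma$ so that the right current enters every branch.

Write $e_v(\varphi)=\int_{\Omega_v}a|\nabla\varphi|^2$.

\begin{proposition}[The energy of $h$]\label{P:energy}
One can fix $\eta$ so that $e_z(h)\le C\eps E_z$ for all small $\eps$, all $\sigma\in\Sigma$ and all $z\in\cT$, with $C$ independent of $\eps$, $\sigma$ and $z$.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{E:source}
\Bigl|\int a\nabla h\cdot\nabla\varphi\Bigr|\lesssim_\eta\sum_v\bigl(\eps E_v\,e_v(\varphi)\bigr)^{1/2}\qquad(\varphi\in H).
\end{equation}
The integral equals $\int f\varphi-\int a\nabla G_0\cdot\nabla\varphi$. On the nodes, $\nabla G_0=0$. Off the nodes and resistors, $a=\eps$ and Cauchy--Schwarz suffices. By \eqref{E:ohm}, the contribution of $R_v$ is $\sigma_vm(v)$ times the difference between the means of $\varphi$ over its two ends. By the trace and Poincar\'e inequalities, the mean over an end lying on $N_u$ has modulus
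$$
\lesssim_\eta\ell(u)^{1-n/2}\|\nabla\varphi\|_{L^2(N_u)}\le\ell(u)^{1-n/2}(\eps e_u(\varphi))^{1/2}.
$$
The same bound with $u=o$ holds for $\int f\varphi$. Since $m(u)\ell(u)^{1-n/2}\approx E_u^{1/2}$, this proves \eqref{E:source}.

Now fix $z$. Let $\zeta_v=L^{-d(v,z)}$, where $d$ is distance in the graph of neighbors. This graph has bounded degree, and neighbors have comparable $E_v$. So we can fix $L$, independent of $\eta$, such that $\sum\zeta_vE_v\lesssim E_z$. A Whitney partition of unity gives a function $\zeta$ with $\zeta\approx\zeta_v$ and $|\nabla\zeta|\lesssim\zeta_v/\ell(v)$ on $\Omega_v$. These constants are also independent of $\eta$.

Extend $h|_{N_v}$, which has mean zero, to a function $h_v$ supported in the interior of $\Omega_v$, with $\|\nabla h_v\|_2\lesssim_\eta\|\nabla h\|_{L^2(N_v)}$. Since $a\lesssim_\eta1$ off the nodes,
\begin{equation}\label{E:extension}
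\int_{\Omega_v\setminus N_v}a|\nabla h_v|^2\lesssim_\eta\eps\,e_v(h).
\end{equation}
The function $h'=h-\sum h_v$ vanishes on all nodes. Integrating along rays from the center of a cube $Q$ gives $\|h'\|_{L^2(Q)}\lesssim\eta\ell(Q)\|\nabla h'\|_{L^2(Q)}$. Integrating along the axis gives the same inequality on each resistor. We use the second of these on the resistors, where $a$ is constant. Elsewhere off the nodes, $a$ takes its minimum value $\eps$, and we use the first. Together they give
\begin{equation}\label{E:thin}
\int a\,|h'|^2\frac{|\nabla\zeta|^2}{\zeta}\le C\eta^2\int a\zeta|\nabla h'|^2,
\end{equation}
with $C$ independent of $\eta$ and $\eps$. Fix $\eta$ so that $C\eta^2\le\frac14$.

We test with $\varphi=\zeta h'+\sum\zeta_vh_v$. This lies in $H$, because $h'/\dist(\cdot,\partial\Omega)\in L^2$ and $\varphi=\zeta_vh$ on $N_v$. On $\Omega_v\setminus N_v$,
$$
\nabla h=\nabla h'+\nabla h_v,\qquad\nabla\varphi=\zeta\nabla h'+h'\nabla\zeta+\zeta_v\nabla h_v .
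$$
Put $W=\sum\zeta_ve_v(h)<\infty$. By \eqref{E:extension}, \eqref{E:thin} and Cauchy--Schwarz, we have $\sum\zeta_v^{-1}e_v(\varphi)\lesssim W$ and
$$
\int a\nabla h\cdot\nabla\varphi\ge\sum_v\zeta_v\int_{N_v}a|\nabla h|^2+\frac12\int a\zeta|\nabla h'|^2-C\sqrt\eps\,W\ge(c-C'\sqrt\eps)\,W .
$$
For small $\eps$, \eqref{E:source} now yields $W\lesssim(\eps\sum\zeta_vE_v)^{1/2}W^{1/2}$. Hence $e_z(h)\le W\lesssim\eps E_z$.
\end{proof}

Define the current from $v$ to $v'$, and the total current into the branch at $z\neq o$, by
$$
I(v,v')=\int a\nabla G\cdot(\chi_{v'}\nabla\chi_v-\chi_v\nabla\chi_{v'}),\qquad
\Phi_z=\sum_{v\notin\cT(z)}\ \sum_{v'\in\cT(z)}I(v,v').
$$
The function $I$ is antisymmetric and vanishes unless $v$ and $v'$ are neighbors.

\begin{proposition}[The choice of $\sigma$]\label{P:tuning}
For small $\eps$, the moduli of the terms of $\Phi_z$ have sum $\lesssim m(z)$. Moreover, there is $\sigma\in\Sigma$ such that $\Phi_z=m(z)$ for all $z\ne o$.
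\end{proposition}

\begin{proof}
The field $\chi_{v'}\nabla\chi_v-\chi_v\nabla\chi_{v'}$ is $O(1/\ell(v))$ and vanishes on the nodes. On $R_z$ it vanishes unless $\{v,v'\}=\{\hat z,z\}$, and it equals $\nabla\chi_{\hat z}$ when $(v,v')=(\hat z,z)$. By Proposition~\ref{P:energy}, the contribution of $h$ to $I(v,v')$ is
$$
\lesssim\ell(v)^{n/2-1}(\eps E_v)^{1/2}\approx\sqrt\eps\,m(v).
$$
The contribution of $G_0$ from outside the resistors is $O(\eps m(v))$. So \eqref{E:ohm} gives $I(\hat z,z)=(\sigma_z+O(\sqrt\eps))m(z)$, while $I(v,v')=O(\sqrt\eps\,m(v))$ if $\{v,v'\}$ is not an edge of $\cT$.

Only one edge of $\cT$ enters $\cT(z)$. By Lemma~\ref{L:boundary}, the series for $\Phi_z$ therefore converges absolutely, with the stated bound and uniformly in $\sigma$, and
$$
|\Phi_z/m(z)-\sigma_z|\le C\sqrt\eps .
$$
Fix $\eps$ with $C\sqrt\eps\le\frac12$. Then $\sigma\mapsto(1+\sigma_z-\Phi_z/m(z))_{z\neq o}$ maps $\Sigma$ into itself.

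This map is continuous. Indeed, if $\tilde\sigma\to\sigma$ coordinatewise, then $\tilde a\to a$ pointwise and boundedly. Testing \eqref{E:weak} with $\tilde G-G\in H$ gives $\eps\|\nabla(\tilde G-G)\|_2\le\|(\tilde a-a)\nabla G\|_2\to0$. So each $I(v,v')$ is continuous in $\sigma$, and hence so is each $\Phi_z$. The Schauder--Tychonoff theorem provides a fixed point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:div}]
Only (c)$\Rightarrow$(b) remains. Take $a$ as in Proposition~\ref{P:tuning}. For $v\ne o$, antisymmetry and absolute convergence give
$$
\int a\nabla G\cdot\nabla\chi_v=\sum_{v'}I(v,v')=\sum_{u:\,\hat u=v}\Phi_u-\Phi_v=0 .
$$
For $v=o$ the term $\Phi_v$ is absent, and the result is $1$. Thus \eqref{E:weak} holds for each $\chi_v$. Any $\varphi\in C_c^\infty(\Omega)$ differs from an element of $H$ by a finite combination of the $\chi_v$. So \eqref{E:weak} holds on all of $H^1_0(\Omega)$.

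Let $\psi$ be smooth, and let $u$ be the corresponding solution of $\Div(a\nabla u)=0$. Put $\psi_v=\psi(y_v)$ and $\tilde\psi=\sum\psi_v\chi_v$. Then $\nabla\tilde\psi$ is bounded and $|\psi-\tilde\psi|\lesssim\dist(\cdot,\partial\Omega)$, so $u-\tilde\psi\in H_0^1(\Omega)$. Since $u$ is harmonic inside $N_o$, we have $u(X_0)=\int fu$. Since $G\in H^1_0(\Omega)$, we have $\int a\nabla G\cdot\nabla u=0$. Testing \eqref{E:weak} with $u-\tilde\psi$ therefore gives
$$
u(X_0)-\psi_o=-\int a\nabla G\cdot\nabla\tilde\psi=\frac12\sum_{v,v'}(\psi_{v'}-\psi_v)I(v,v').
$$
Substitute $\psi_v=\psi_o+\sum_{z\ne o}(\psi_z-\psi_{\hat z})\mathbf 1_{\cT(z)}(v)$. As $|\psi_z-\psi_{\hat z}|\lesssim\ell(z)$, Proposition~\ref{P:tuning} and \eqref{E:summable} allow us to change the order of summation:
$$
u(X_0)-\psi_o=\sum_{z\ne o}(\psi_z-\psi_{\hat z})\Phi_z=\int\sum_{z\neq o}(\psi_z-\psi_{\hat z})\mathbf 1_{S_z}(y)\,d\mu(y).
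$$
The last sum telescopes along the ray of $y$ to $\psi(y)-\psi_o$. Hence $u(X_0)=\int\psi\,d\mu$.
\end{proof}

\subsection{The Null Sets}\label{S:null}

The operators $P_k^\pm$ preserve order. They do not increase uniform distances or Lipschitz constants, and $\|P_k^\pm\varphi-\varphi\|_\infty\lesssim2^{-k}\operatorname{Lip}\varphi$. So for bounded Lipschitz $\varphi$, the limit
$$
V_k^\pm\varphi=\lim_{j\to\infty}P_k^\pm\cdots P_j^\pm\varphi
$$
exists, with error $O(2^{-j}\operatorname{Lip}\varphi)$ at stage $j$. Also $V^\pm_k\varphi=P^\pm_kV^\pm_{k+1}\varphi$. As $j\to\infty$, the functions $V_k^\pm\varphi_j$ decrease to a function $U_k^\pm\geq0$. Since $\operatorname{Lip}\varphi_j\le2^{j/2}$, the limit $c_\delta^\pm(K)$ exists and equals $U_0^\pm(0)$.

Consider walks $X_0=0$, $X_{k+1}=X_k+2^{-k}\xi_k$ of the following kind. With probability $\delta$, independently of the past $\cF_k$, the step $\xi_k$ is drawn from the density $p$. Otherwise it is a point of the closed unit ball, chosen as a Borel function of the past. We call these choices a \emph{strategy}. The walk has a limit $X_\infty$. If the strategy always maximizes $V^+_{k+1}\varphi$, then $V_k^+\varphi(X_k)$ is a martingale, so $\E\varphi(X_\infty)=V_0^+\varphi(0)$. The same holds for minima and $V^-$, and for other starting points and times.

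\begin{lemma}[From walks to measures]\label{L:walk}
For any strategy, the law $\nu$ of $X_\infty$ satisfies \eqref{E:doubling} on $\R^d$ for $r\le1$, with $C=C(\delta,d)$. These laws are tight. Any weak limit of them has the same null sets as some doubling measure on $\R^d$.
\end{lemma}

\begin{proof}
Let $r=2^{-k}$ and $x'=(x-X_k)/r$. Write $X_\infty=X_k+r(\xi_k+Z)$, where $Z=\sum_{i\ge1}2^{-i}\xi_{k+i}$. For $0\leq t\le\frac34$ we have $\E[e^{t|\xi_i|}\mid\cF_i]\le1+Ct$. Hence
\begin{equation}\label{E:moment}
\E\bigl[e^{3|Z|/2}\bigm|\cF_{k+1}\bigr]\le C .
\end{equation}
This gives tightness. It also gives $\PP(X_\infty\in B(x,4r)\mid\cF_{k+1})\lesssim e^{-3|x'-\xi_k|/2}$. Averaging over $\xi_k$, we get
$$
\PP(X_\infty\in B(x,4r)\mid\cF_k)\lesssim e^{-|x'|}.
$$
For a matching lower bound, fix a large $i_0=i_0(d)$. With conditional probability $\gtrsim_\delta e^{-|x'|}$, we have $|\xi_k-x'|<\frac13$ and $|\xi_{k+i}|<\frac13$ for $1\le i\le i_0$. Given this, Markov's inequality shows that the remaining terms of $Z$ contribute less than $\frac13$ with probability at least $\frac12$. So
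$$
\PP(X_\infty\in B(x,r)\mid\cF_k)\gtrsim_\delta e^{-|x'|}.
$$
Taking expectations proves the first assertion. It passes to a weak limit $\nu$, with a larger constant. Then $d\mu(x)=d\nu(x)/\nu(B(x,1))$ is doubling at small scales and gives mass $\approx1$ to every unit ball. So it is doubling on $\R^d$.
\end{proof}

For the other direction, let $\mu$ be doubling on $\R^d$. Let $\beta_k$ be the uniform probability density on $B(0,2^{-k})$, and put $m_k=\mu*\beta_k*\beta_{k+1}*\cdots$. By doubling,
\begin{equation}\label{E:mk}
m_k(x)\approx2^{kd}\mu(B(x,2^{-k})),\qquad m_k(x+2^{-k}h)\lesssim(1+|h|)^Cm_k(x).
\end{equation}

\begin{lemma}[From measures to walks]\label{L:compare}
There is $\delta>0$, depending on $\mu$, such that for all $k\ge0$ and all compactly supported Lipschitz $\varphi\ge0$,
$$
\int(V_k^-\varphi)\,m_k\,dx\le\int\varphi\,d\mu\le\int(V_k^+\varphi)\,m_k\,dx<\infty .
$$
\end{lemma}

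\begin{proof}
The moment bounds used for \eqref{E:moment} give $V_k^\pm\varphi(x)\le C_\varphi e^{-|x|/2}$, uniformly in $k$. So the integrals are finite, and they tend to $\int\varphi\,d\mu$ as $k\to\infty$. Since $P_k^-u=-P_k^+(-u)$, it suffices to show that
\begin{equation}\label{E:onestep}
\int(P_k^+u)\,m_k\ge\int u\,m_{k+1}
\end{equation}
for continuous, exponentially decaying $u$.

Put $r=2^{-k}$ and $Ru=\beta_k*(um_{k+1})/m_k$. Then $Ru(x)$ is an average of $u$ over $B(x,r)$ with weight $\approx1$, and $\int(Ru)m_k=\int um_{k+1}$. Let
$$
D(x)=\sup_{B(x,r)}u-Ru(x).
$$
This is comparable to the mean over $B(x,r)$ of the nonnegative function $\sup_{B(x,r)}u-u$. So for $|h|\le1$, the mean of $|u(z+rh)-u(z)|$ over $z\in B(x-rh/2,r/2)$ is $\lesssim D(x)$. Integrate this against $m_k(x)\,dx$. For larger $h$, divide $h$ into steps of length at most one. With \eqref{E:mk}, we obtain
$$
\int|u(z+rh)-u(z)|\,m_k(z)\,dz\lesssim(1+|h|)^{C+1}\int Dm_k\qquad(h\in\R^d).
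$$
Write $Su(x)=\int u(x+rh)p(h)\,dh$. Averaging over $h$ bounds both $\int|Su-u|m_k$ and $\int|Ru-u|m_k$ by a constant times $\int Dm_k$. Since
$$
P_k^+u-Ru=(1-\delta)D+\delta(Su-Ru),
$$
inequality \eqref{E:onestep} holds for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:null}]
(i) Suppose $c_\delta^+(K)>0$. Choose strategies whose laws satisfy $\int\varphi_j\,d\nu_j=V_0^+\varphi_j(0)\ge c_\delta^+(K)$. The $\varphi_j$ decrease to $\mathbf 1_K$, so a subsequential weak limit has $\nu(K)\ge c_\delta^+(K)$. Lemma~\ref{L:walk} gives a doubling measure that charges $K$.

Conversely, let $\mu$ be doubling with $\mu(K)>0$, and take $\delta$ from Lemma~\ref{L:compare}. Then $\int U_1^+m_1\ge\mu(K)>0$, so $c^+_\delta(K)\ge\delta\int U_1^+p>0$.

(ii) Infima commute with decreasing limits, so
\begin{equation}\label{E:bellman}
U_k^-(x)=(1-\delta)\inf_{|h|\le1}U^-_{k+1}(x+2^{-k}h)+\delta\int U^-_{k+1}(x+2^{-k}h)p(h)\,dh .
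\end{equation}
Suppose $\mu$ is doubling and $\mu(K)=0$. For the $\delta$ of Lemma~\ref{L:compare}, we get $U_1^-=0$ almost everywhere. Then \eqref{E:bellman} gives $c_\delta^-(K)=0$.

Conversely, suppose $c_\delta^-(K)=0$. By \eqref{E:bellman} and induction, $U_k^-=0$ almost everywhere for each $k\ge1$. By \eqref{E:bellman} again, every $U_k^-$ vanishes identically. We define a strategy in blocks of steps. If a block starts at time $k$, let $j$ be the least integer greater than $\max\{k,j_0\}$ with $V_k^-\varphi_j(X_k)\le\frac14$. Follow the minimizing strategy for $\varphi_j$ until time $j$, and then start a new block. Whatever happens afterwards,
$$
\PP(X_\infty\in K\mid\cF_k)\le\E[\varphi_j(X_\infty)\mid\cF_k]\le\tfrac14+C2^{-j/2}\le\tfrac12,
$$
provided $j_0=j_0(d)$ is large. Almost surely, this holds at infinitely many times $k$. By L\'evy's zero--one law, $\PP(X_\infty\in K)=0$. Lemma~\ref{L:walk} now gives a doubling measure that vanishes on $K$.
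\end{proof}

One last remark: the conductivity of \S\ref{S:cond} was built without using the capacity density condition. Its upper and lower bounds depend only on $n$, the uniformity constant of $\Omega$, the constants in \eqref{E:doubling} and \eqref{E:decay}, and $\dist(X_0,\partial\Omega)/\diam\Omega$.

\begin{thebibliography}{99}

\bibitem{AHMT} M. Akman, S. Hofmann, J. M. Martell and T. Toro, \emph{Perturbation of elliptic operators in 1-sided NTA domains satisfying the capacity density condition}, Forum Math. 35 (2023).

\bibitem{AM} J. Azzam and M. Mourgoglou, \emph{A characterization of 1-rectifiable doubling measures with connected supports}, Anal. PDE 9 (2016).

\bibitem{Badger} M. Badger, \emph{Rectifiable measures in Ahlfors regular spaces: endpoint constructions}, arXiv:2611.14313.

\bibitem{BS1} M. Badger and R. Schul, \emph{Multiscale analysis of 1-rectifiable measures II: characterizations}, Anal. Geom. Metr. Spaces 5 (2017).

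\bibitem{BS2} M. Badger and R. Schul, \emph{Square packings and rectifiable doubling measures}, Discrete Anal. (2025).

\bibitem{Bauman} P. Bauman, \emph{Positive solutions of elliptic equations in nondivergence form and their adjoints}, Ark. Mat. 22 (1984).

\bibitem{BA} A. Beurling and L. Ahlfors, \emph{The boundary correspondence under quasiconformal mappings}, Acta Math. 96 (1956).

\bibitem{BP} L. Borcea and G. Papanicolaou, \emph{Network approximation for transport properties of high contrast materials}, SIAM J. Appl. Math. 58 (1998).

\bibitem{CFK} L. Caffarelli, E. Fabes and C. Kenig, \emph{Completely singular elliptic-harmonic measures}, Indiana Univ. Math. J. 30 (1981).

\bibitem{CFMS} L. Caffarelli, E. Fabes, S. Mortola and S. Salsa, \emph{Boundary behavior of nonnegative solutions of elliptic operators in divergence form}, Indiana Univ. Math. J. 30 (1981).

\bibitem{Christ} M. Christ, \emph{A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral}, Colloq. Math. 60/61 (1990).

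\bibitem{CS} M. Cs\"ornyei and V. Suomala, \emph{On Cantor sets and doubling measures}, J. Math. Anal. Appl. 393 (2012).

\bibitem{DM} G. David and S. Mayboroda, \emph{Good elliptic operators on Cantor sets}, Adv. Math. 383 (2021).

\bibitem{FGMS} E. Fabes, N. Garofalo, S. Mar\'in-Malave and S. Salsa, \emph{Fatou theorems for some nonlinear elliptic equations}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem{GKS} J. Garnett, R. Killip and R. Schul, \emph{A doubling measure on $\R^d$ can charge a rectifiable curve}, Proc. Amer. Math. Soc. 138 (2010).

\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{KM} N. Kajino and M. Murugan, \emph{Heat kernel estimates for boundary traces of reflected diffusions on uniform domains}, arXiv:2312.08546.

\bibitem{ORS} T. Ojala, T. Rajala and V. Suomala, \emph{Thin and fat sets for doubling measures in metric spaces}, Studia Math. 208 (2012).

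\bibitem{PS} Y. Peres and S. Sheffield, \emph{Tug-of-war with noise: a game-theoretic view of the $p$-Laplacian}, Duke Math. J. 145 (2008).

\bibitem{Perstneva} P. Perstneva, \emph{Good elliptic operators on snowflakes}, arXiv preprint, 2023.

\bibitem{SW} S. Staples and L. Ward, \emph{Quasisymmetrically thick sets}, Ann. Acad. Sci. Fenn. Math. 23 (1998).

\bibitem{Stein} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton Univ. Press, 1970.

\bibitem{Wu1} J.-M. Wu, \emph{Null sets for doubling and dyadic doubling measures}, Ann. Acad. Sci. Fenn. Ser. A I Math. 18 (1993).

\bibitem{Wu2} J.-M. Wu, \emph{Harmonic measures for elliptic operators of nondivergence form}, Potential Anal. 5 (1996).

\end{thebibliography}

\end{document}
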